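\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[proposition]{Conjecture}

\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
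\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Dimension of limit sets and self-affine sets]{Hausdorff dimension of complex hyperbolic limit sets and of self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Euclidean Hausdorff dimension of the conical limit set of every non-elementary discrete group of automorphisms of the unit ball in $\Cb^m$. For a Zariski dense group with critical exponent $\delta$ it equals $\min\{\delta, m-1+\delta/2\}$. The same argument proves Falconer's dimension formula, in every dimension, for strongly separated self-affine sets with Zariski dense linear parts.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the limit set of a discrete group acting on the unit ball $\Bb^m\subset\Cb^m$. In real hyperbolic geometry, the Hausdorff dimension of the conical limit set equals the critical exponent~\cite{BJ}. The proof depends on the boundary action being conformal. When $m\geq 2$, the group $\Aut(\Bb^m)$ of biholomorphisms of the ball does not act conformally on the round sphere, and the dimension has been known only in special cases.

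Let $d_{\Bb}$ be the invariant distance on $\Bb^m$ with $\tanh d_{\Bb}(0,z)=\norm{z}$. A discrete group $\Gamma<\Aut(\Bb^m)$ has \emph{critical exponent}
$$
\delta(\Gamma):=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\,d_{\Bb}(0,\gamma0)}<\infty\Big\}.
$$
Its \emph{limit set} is $\Lambda(\Gamma):=\overline{\Gamma\cdot0}\cap\partial\Bb^m$, and $\Gamma$ is \emph{non-elementary} if this set has at least three points. The \emph{conical limit set} $\Lambda_c(\Gamma)$ consists of the $x\in\partial\Bb^m$ for which there is $C>0$ with
$$
\abs{1-\ip{x,\gamma0}}\leq C\big(1-\norm{\gamma0}^2\big)
$$
for infinitely many $\gamma\in\Gamma$. Equivalently, infinitely many orbit points lie within bounded distance of the geodesic ray from $0$ to $x$. Throughout, $\dim$ denotes Hausdorff dimension in the Euclidean metric.

\begin{example}
Let $\Gamma$ be non-elementary. If it preserves the real ball $\Bb^m\cap\Rb^m$, then $\dim\Lambda_c(\Gamma)=\delta(\Gamma)$. If it preserves a complex line, then $\dim\Lambda_c(\Gamma)=\delta(\Gamma)/2$. If it is a lattice, then $\delta(\Gamma)=2m$ and $\dim\Lambda_c(\Gamma)=2m-1$.
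\end{example}

So the critical exponent alone does not determine the dimension. A covering argument gives an upper bound, and one expects it to be attained unless there is an algebraic obstruction.

\begin{conjecture}\label{conj:main}If $\Gamma<\Aut(\Bb^m)$ is discrete and Zariski dense, then $\dim\Lambda_c(\Gamma)=\min\{\delta(\Gamma),\,m-1+\delta(\Gamma)/2\}$.
\end{conjecture}

The closest earlier results known to us are the following, where $\delta=\delta(\Gamma)$.
\begin{enumerate}
\item In the Carnot metric of the sphere the dimension is $\delta$, by work of Corlette~\cite{Cor}, Corlette--Iozzi~\cite{CI}, and Paulin~\cite{Pau}.
\item The comparison theorems of Balogh--Rickly--Serra Cassano~\cite{BRS} and Balogh--Tyson--Warhurst~\cite{BTW} then give
$$
\max\{\delta/2,\delta-1\}\leq\dim\Lambda_c(\Gamma)\leq\min\{\delta,m-1+\delta/2\}.
$$
For general subsets of the sphere neither bound can be improved.
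\item Dufloux~\cite{Duf} took up the Euclidean problem. He proved a lower bound in terms of the dimension of the Patterson--Sullivan measure along complex lines, and showed that the dimension is $\delta$ for a class of ``well-positioned'' Schottky groups.
\end{enumerate}

We prove Conjecture~\ref{conj:main}, and in fact compute the dimension for all non-elementary groups.

\begin{theorem}\label{thm:main}
Let $\Gamma<\Aut(\Bb^m)$ be discrete and non-elementary, and let $k$ be the dimension of the smallest complex affine subspace containing $\Lambda(\Gamma)$. Then
$$
\dim\Lambda_c(\Gamma)=\min\Big\{\delta(\Gamma),\ k-1+\frac{\delta(\Gamma)}{2}\Big\}.
$$
\end{theorem}

A Zariski dense group has $k=m$. For a geometrically finite group $\Lambda(\Gamma)\smallsetminus\Lambda_c(\Gamma)$ is countable, so the formula also gives $\dim\Lambda(\Gamma)$.

Conjecture~\ref{conj:main} has a well-known counterpart in fractal geometry. Let $\varphi_i(x)=A_ix+b_i$, $i\in I$, be finitely many invertible affine contractions of $\Rb^d$, and let $K=\bigcup_i\varphi_i(K)$ be their attractor. The system is \emph{strongly separated} if this union is disjoint. Falconer~\cite{Fal} bounded $\dim K$ from above by the \emph{affinity dimension}, an explicit function of the $A_i$. He also showed that, for small $\norm{A_i}$, equality holds for almost every choice of the $b_i$. The problem is to prove equality for a given system.

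B\'ar\'any--Hochman--Rapaport~\cite{BHR} solved this problem for strongly irreducible systems in the plane. Rapaport~\cite{Rap} and Morris--Sert~\cite{MS} solved it in $\Rb^3$. These papers allow a weaker separation condition than ours. Our method has no restriction on the dimension.

\begin{theorem}\label{thm:affine}
Suppose $d\geq2$, the system $\{\varphi_i\}_{i\in I}$ is strongly separated, and the Zariski closure of the group generated by the $A_i$ contains $\mathsf{SL}(d,\Rb)$. Then:
\begin{enumerate}
\item For every positive probability vector $p$, the dimension of the self-affine measure $\mu=\sum_i p_i(\varphi_i)_*\mu$ equals its Lyapunov dimension.
\item $\dim K$ equals the affinity dimension.
\end{enumerate}
\end{theorem}

The definitions are recalled in Section~\ref{sec:affine}. For Anosov subgroups of $\mathsf{SL}(3,\Rb)$, a formula of the same kind is due to Li--Pan--Xu~\cite{LPX}.

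\subsection{Outline of the proof}
Our argument shares two ingredients with the rigidity theorem of Huang--Park--Skenderi--Srimurthy--Wen--Zimmer~\cite{HPSSWZ}. They observe that a loxodromic automorphism contracts the complex line through its fixed points at twice the exponential rate of all other directions, so that Euclidean estimates detect complex lines. They then use Zariski density to pass from some lines to all lines. Here the gap in rates and Zariski density are applied to measures instead of maps.

For $\theta\in\partial\Bb^m$, let $\pi_\theta$ be the projection of the sphere along the complex lines through $\theta$. The proof for Zariski dense $\Gamma$ has four steps.
\begin{enumerate}
\item We construct a stationary measure $\mu$ on $\Lambda_c(\Gamma)$ whose entropy $h$ and Lyapunov exponent $\chi$ satisfy $h/\chi\geq\delta(\Gamma)-\eps$ (Section~\ref{sec:schottky}).
\item Because of the gap in contraction rates, a small Euclidean ball pulls back to a thin tube around a complex line. This gives $\dim\mu\geq(2h-\beta)/2\chi$, where $\beta$ is the entropy carried by the fibers of $\pi_\theta$ (Section~\ref{sec:tubes}).
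\item Suppose $\beta>0$, so that typical fibers contain many points. Replacing $\theta$ by a nearby point $\theta'$ slides the different parts of a fiber by different multiples of $\theta'-\theta$. But at small scales all of these parts have proportional projections, both from $\theta$ and from $\theta'$. Hence $(\pi_\theta)_*\mu$ is almost invariant under small translations (Section~\ref{sec:shear}).
\item By Zariski density these translations span. So $(\pi_\theta)_*\mu$ has dimension $2m-2$, which determines $\beta$ (Section~\ref{sec:full}).
\end{enumerate}

Step (1) follows Bishop--Jones~\cite{BJ}; Zariski dense semigroups of large exponent also appear in~\cite{Ske}. Step (2) is the method of Ledrappier--Young~\cite{LY}, in the form given by Feng--Hu~\cite{FH}. Step (3) is the main point. It is in the spirit of Wu's results on exceptional projections~\cite{Wu} and of the drift argument of Benoist--Quint~\cite{BQ1}. It takes the place that Hochman's inverse theorem~\cite{Hoc} has in~\cite{BHR,Rap,LPX}. Its proof is an $L^1$ estimate that applies to ellipsoids of any shape, and this is what gives Theorem~\ref{thm:affine} in all dimensions.

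\section{Background}

\subsection{Conventions}
\begin{itemize}
\item $\ip{\cdot,\cdot}$ is linear in the first variable, and $B$ is the closed unit ball of $\Rb^d$.
\item $a\asymp b$ means that $a/b$ lies between two positive constants.
\item Random variables $Z_j\in[0,\infty]$ are \emph{bounded in probability} if $\limsup_j\Pb(Z_j>M)\to0$ as $M\to\infty$.
\item A measure $\nu$ is \emph{exact dimensional} of dimension $\alpha$ if $\log\nu(y+rB)/\log r\to\alpha$ as $r\to0$, for $\nu$-a.e. $y$.
\end{itemize}

\subsection{Automorphisms of the ball}
Identify $\Aut(\Bb^m)$ with $\mathsf{PU}(m,1)$, and let $[\cdot,\cdot]$ be the Hermitian form on $\Cb^{m+1}$. Writing $\hat z=(z,1)$, we have $[\hat z,\hat w]=\ip{z,w}-1$. The function
$$
\varrho(z,w):=\abs{1-\ip{z,w}}^{1/2}
$$
satisfies the triangle inequality on $\overline{\Bb^m}$~\cite[Proposition 5.1.2]{Rud}. If $x\in\partial\Bb^m$, then
\begin{equation}\label{eq:compare}
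\varrho(x,z)^2\leq\norm{x-z}\leq\sqrt2\,\varrho(x,z).
\end{equation}
For $g\in\Aut(\Bb^m)$, put
$$
J_g(z):=\frac{\sqrt{1-\norm{g^{-1}0}^2}}{\abs{1-\ip{z,g^{-1}0}}}.
$$
A lift $\tilde g\in\mathsf{U}(m,1)$ satisfies $\tilde g\hat z=\lambda\,\widehat{gz}$ with $\abs\lambda=J_g(z)^{-1}$. Therefore
\begin{equation}\label{eq:cocycle}
J_{gg'}(z)=J_g(g'z)J_{g'}(z),\qquad\varrho(gz,gw)^2=J_g(z)J_g(w)\varrho(z,w)^2,
\end{equation}
and $\cosh d_{\Bb}(z,w)=\varrho(z,w)^2(1-\norm z^2)^{-1/2}(1-\norm w^2)^{-1/2}$.

We also use north-south dynamics~\cite[Theorem 2.5]{HPSSWZ}: if $g_n0\to x$ and $g_n^{-1}0\to y$ with $x,y\in\partial\Bb^m$, then $g_n\to x$ locally uniformly on $\overline{\Bb^m}\smallsetminus\{y\}$.

\subsection{Zariski density}
We regard $\mathsf{PU}(m,1)$ as a real algebraic group. It is irreducible, so a Zariski dense subgroup is not covered by finitely many proper algebraic subsets. No orbit of such a subgroup in $\partial\Bb^m$ lies in a proper real algebraic subset of the sphere~\cite[Proposition 2.7]{HPSSWZ}.

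\subsection{Entropy at a given scale}
For a compactly supported probability measure $\nu$ on $\Rb^d$ and $L\in\mathsf{GL}(d,\Rb)$, define
$$
H(\nu;L):=-\int\log\nu(y+LB)\,d\nu(y).
$$
We write $H(\nu;r)$ when $L=r\,\mathrm{Id}$. Up to an additive error depending only on $d$, this is the Shannon entropy of $\nu$ with respect to the image under $L$ of any grid of unit cubes.

For a subspace $E$, let $S_{E,t}$ be the linear map that multiplies $E$ by $t$ and fixes $E^\perp$ pointwise. Counting cubes gives
\begin{align}
H(\nu;L)&\leq H(\nu;aL)+d\log a+C_d &&(a\geq1),\label{eq:H1}\\
H(\nu;LS_{E,t})&\leq H(\nu;L)+(\dim E)\log(1/t)+C_d &&(0<t\leq1).\label{eq:H2}
\end{align}
If $\nu$ is exact dimensional of dimension $\alpha$, then $H(\nu;r)/\log(1/r)\to\alpha$ as $r\to0$~\cite{You}.

\section{Projections along complex lines}

For distinct $\theta,x\in\partial\Bb^m$, define
$$
\pi_\theta(x):=\frac{x-\theta}{1-\ip{x,\theta}}.
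$$
Then $\pi_\theta$ maps $\partial\Bb^m\smallsetminus\{\theta\}$ onto the affine hyperplane $-\theta+\theta^\perp$, which has real dimension $2m-2$. Its fibers lie on the complex lines through $\theta$. The two lemmas below are related to the contraction rates of~\cite[Theorem 3.2]{HPSSWZ}.

\begin{lemma}\label{lem:similarity}
If $g\in\Aut(\Bb^m)$ and $x,x'\neq\theta$, then
$$
\norm{\pi_{g\theta}(gx)-\pi_{g\theta}(gx')}=J_g(\theta)^{-1}\norm{\pi_\theta(x)-\pi_\theta(x')}.
$$
\end{lemma}

\begin{proof}
Let $\xi_x:=\hat x/(1-\ip{x,\theta})$ be the multiple of $\hat x$ with $[\xi_x,\hat\theta]=-1$. The vector $\xi_x-\xi_{x'}$ is orthogonal to the null vector $\hat\theta$, and differs from $(\pi_\theta x-\pi_\theta x',0)$ by a multiple of $\hat\theta$. Thus
$$
[\xi_x-\xi_{x'},\xi_x-\xi_{x'}]=\norm{\pi_\theta x-\pi_\theta x'}^2.
$$
If $\tilde g\hat\theta=\lambda\widehat{g\theta}$, then the corresponding vector for the pair $(g\theta,gx)$ is $\bar\lambda\tilde g\xi_x$. Since $\abs\lambda=J_g(\theta)^{-1}$, the lemma follows.
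\end{proof}

\begin{lemma}\label{lem:slide}
Let $U^+,U^-\subset\partial\Bb^m$ be disjoint compact sets. If $\theta,\theta'\in U^-$, $x,x'\in U^+$, and $\pi_\theta(x)=\pi_\theta(x')$, then
$$
\pi_{\theta'}(x)-\pi_{\theta'}(x')=c(\theta,x,x')\,(\theta'-\theta)+O\big(\varrho(\theta,\theta')^2\big),
$$
where the implied constant depends only on $U^\pm$ and
$$
c(\theta,x,x'):=\frac1{1-\ip{x',\theta}}-\frac1{1-\ip{x,\theta}}.
$$
Moreover, $c(\theta,x,x')\neq0$ when $x\neq x'$.
\end{lemma}

\begin{proof}
We may assume that $\varrho(\theta,\theta')$ is small. Put $y=\pi_\theta(x)$, $s=1-\ip{x,\theta}$, and $\zeta=\theta'-\theta$. Then $x=\theta+sy$ and $\ip{y,\theta}=-1$. Also $\abs{\ip{\theta,\zeta}}=\varrho(\theta,\theta')^2$ and $\norm\zeta^2\leq2\varrho(\theta,\theta')^2$. Hence
$$
\pi_{\theta'}(x)=\frac{y-\zeta/s}{1-\ip{y,\zeta}-\ip{\theta,\zeta}/s}=y+\ip{y,\zeta}y-\frac\zeta s+O\big(\varrho(\theta,\theta')^2\big).
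$$
Now subtract the same formula for $x'$. The last assertion holds because $y$ and $s$ determine $x$.
\end{proof}

\section{Comparing nearby projections}\label{sec:shear}

This section uses no dynamics. Let $(K,\mu)$ and $(\Theta,\eta)$ be compact metric spaces with Borel probability measures, and let $(\theta,x)\mapsto\pi_\theta(x)\in\Rb^d$ be a continuous map on $\Theta\times K$. Put $\nu_\theta:=(\pi_\theta)_*\mu$. Disintegrating $\eta\otimes\mu$ over the map $(\theta,x)\mapsto(\theta,\pi_\theta x)$ gives conditional measures $\mu_{\theta,y}$ on the fibers $\pi_\theta^{-1}(y)$.

Fix $l\geq1$ and a probability space with a sub-$\sigma$-algebra $\Fc$. Suppose we are given the following $\Fc$-measurable objects: a point $\theta\in\Theta$ and, for each $j\geq1$, points $\theta_j^1,\dots,\theta_j^l\in\Theta$, a matrix $L_j\in\mathsf{GL}(d,\Rb)$, and an $l$-dimensional subspace $E_j\subset\Rb^d$.

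Let $X$ have law $\mu$ and be independent of $\Fc$, and put $Y:=\pi_\theta(X)$. Let $X'$ have conditional law $\mu_{\theta,Y}$ given $\Fc$ and $X$. Define
$$
u_j^i:=L_j^{-1}\big(\pi_{\theta_j^i}-\pi_\theta\big):K\to\Rb^d,\qquad v_j^i:=u_j^i(X)-u_j^i(X').
$$
We make three assumptions.
\begin{enumerate}
\item[(A)] $\theta$ and each $\theta_j^i$ have law $\eta$. Further, $\theta_j^i\to\theta$ and $\norm{L_j}\to0$ in probability.
\item[(B)] The supremum norms and Lipschitz constants of the $u_j^i$ are bounded in probability.
\item[(C)] $\dist(v_j^i,E_j)\to0$ in probability, and the reciprocal of the least singular value of the matrix $(v_j^1,\dots,v_j^l)$ is bounded in probability.
\end{enumerate}

\begin{theorem}\label{thm:shear}
For every $\eps>0$ there is $C_\eps>0$ with the following property. If $R\geq1$ and $t_j\in[1/R,R]$ are $\Fc$-measurable, then
$$
\liminf_{j\to\infty}\Eb\Big[H(\nu_\theta;L_j)-H(\nu_\theta;L_jS_{E_j,t_j})-l\log t_j\Big]\geq-\eps\log R-C_\eps.
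$$
\end{theorem}

We first show that translating by integer combinations of the vectors $L_jv_j^i$ does not lose much mass.

\begin{lemma}\label{lem:translate}
For every $n\in\Zb^l$, the probability that
\begin{equation}\label{eq:translate}
\nu_\theta\Big(Y+L_j\sum_in_iv_j^i+4L_jB\Big)\geq\frac12\,\nu_\theta(Y+L_jB)
\end{equation}
tends to $1$ as $j\to\infty$.
\end{lemma}

\begin{proof}
We omit the index $j$. Constants $C$ depend only on $d$, $l$ and $n$. Fix $\eps>0$ with $2\eps\sum\abs{n_i}\leq1$. Choose $M$ so that, for large $j$, the event $\Gc\in\Fc$ on which all the norms in (B) are at most $M$ has probability at least $1-\eps$. Choose a finite Borel partition of $K$ into sets $P$ of diameter at most $\eps/M$. Pick $x_P\in P$ and write $u^i_P:=u^i(x_P)$.

The functions $a_P(\theta,y):=\mu_{\theta,y}(P)$ form a map to the simplex of probability vectors. Approximate it by a uniformly continuous map $(b_P)$ from $\Theta\times\Rb^d$ to the same simplex, so that
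$$
\int e\,d\eta\leq\eps,\qquad\text{where}\quad e(\theta):=\sum_P\int\abs{a_P(\theta,y)-b_P(\theta,y)}d\nu_\theta(y).
$$
From now on $b_P$ means $b_P(\theta,\cdot)$, and $o(1)$ is a bounded random variable that tends to $0$ in probability. All estimates are made on $\Gc$.

Let $\kappa$ be the uniform probability density on $2LB$. It satisfies $\norm{\kappa(\cdot-Lw)-\kappa}_1\leq C\norm w$. Put
$$
f:=\nu_\theta*\kappa,\qquad f_P:=\big((\pi_\theta)_*(\mu|_P)\big)*\kappa,
$$
and define $f^i$ and $f^i_P$ in the same way using $\theta^i$. We have $(\pi_\theta)_*(\mu|_P)=a_P(\theta,\cdot)\nu_\theta$, and likewise for $\theta^i$. So (A) and uniform continuity give
$$
\sum_P\norm{f_P-b_Pf}_1\leq e(\theta)+o(1),\qquad\sum_P\norm{f^i_P-b_Pf^i}_1\leq e(\theta^i)+o(1).
$$
On the other hand, $\pi_{\theta^i}=\pi_\theta+Lu^i$ and $\norm{u^i-u^i_P}\leq\eps$ on $P$. Thus
$$
\norm{f^i_P-f_P(\cdot-Lu^i_P)}_1\leq C\eps\mu(P).
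$$
Translation by a bounded multiple of $\norm L$ changes $b_P$ by $o(1)$ uniformly. So these three estimates combine to give
\begin{equation}\label{eq:common}
\sum_P\int b_P(y)\abs{f^i(y)-f(y-Lu^i_P)}dy\leq e(\theta)+e(\theta^i)+C\eps+o(1).
\end{equation}

The function $f^i$ in~\eqref{eq:common} does not depend on $P$, and we now eliminate it. For a family of vectors $w=(w_{PQ})$ indexed by pairs of partition elements, put
$$
\Nc(w):=\sum_{P,Q}\int b_P(y)b_Q(y)\abs{f(y+Lw_{PQ})-f(y)}dy.
$$
Let $w^i_{PQ}:=u^i_P-u^i_Q$. Since $\sum_Qb_Q=1$, the triangle inequality and a change of variables show that $\Nc(w^i)$ is at most twice the right side of~\eqref{eq:common}. For bounded families we also have $\Nc(w\pm w')\leq\Nc(w)+\Nc(w')+o(1)$. Both $\theta$ and $\theta^i$ have law $\eta$, so the family $w:=\sum_in_iw^i$ satisfies
$$
\limsup_{j\to\infty}\Eb\big[1_{\Gc}\,\Nc(w)\big]\leq C\eps.
$$

Let $D_{PQ}:=\{y:f(y+Lw_{PQ})<f(y)/2\}$. Then
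$$
\sum_{P,Q}\int_{D_{PQ}}b_Pb_Qf\leq2\Nc(w).
$$
Take $W$ uniform in $2B$ and independent of everything else. Given $\Fc$, the point $Y+LW$ has density $f$. Given $\Fc$, $Y$ and $W$, the event $\{X\in P,\,X'\in Q\}$ has probability $a_P(\theta,Y)a_Q(\theta,Y)$. Replacing these weights by $b_Pb_Q(Y+LW)$ costs at most $2e(\theta)+o(1)$. Hence, if $P$ and $Q$ now denote the elements containing $X$ and $X'$,
\begin{equation}\label{eq:bad}
\limsup_{j\to\infty}\Pb\big(\Gc\cap\{Y+LW\in D_{PQ}\}\big)\leq C\eps.
\end{equation}

On $\Gc$ we have $\norm{w_{PQ}-\sum_in_iv^i}\leq1$. If also $\norm W\leq1$, then
$$
Y+LB\subset Y+LW+2LB
$$
and
$$
Y+LW+Lw_{PQ}+2LB\subset Y+L\sum_in_iv^i+4LB.
$$
In this case the failure of~\eqref{eq:translate} forces $Y+LW\in D_{PQ}$. The event $\norm W\leq1$ is independent of the others and has probability $2^{-d}$. By~\eqref{eq:bad}, the probability that~\eqref{eq:translate} fails has upper limit at most $\eps+2^dC\eps$. Now let $\eps\to0$.
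\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shear}]
Again omit $j$, and write $S=S_{E,t}$. On the event $t<1$, the expression in brackets is at least $-C_d$ by~\eqref{eq:H2}. So consider the event $t\geq1$.

By (B), (C) and Lemma~\ref{lem:translate}, there is $M\geq1$, independent of $R$, such that for large $j$ the following hold with probability at least $1-\eps/l$:
\begin{itemize}
\item $\norm{v^i}\leq M$ and $\dist(v^i,E)\leq1/(lR)$ for all $i$,
\item the least singular value of $(v^1,\dots,v^l)$ is at least $1/M$,
\item \eqref{eq:translate} holds for all $n\in\Zb^l\cap[0,R]^l$.
\end{itemize}
On this event, consider the balls $\sum_in_iv^i+4B$ with $0\leq n_i<t$. There are at least $t^l$ of them. Their centers are $1/M$-separated, so no point lies in more than $(8M+1)^d$ of them. They are all contained in $aSB$, where $a:=lM+5$. Therefore
$$
\log\frac{\nu_\theta(Y+aLSB)}{\nu_\theta(Y+LB)}\geq l\log t-\log\big(2(8M+1)^d\big).
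$$
Off this event the left side is still non-negative, while $l\log t\leq l\log R$. The conditional expectation of the left side given $\Fc$ is $H(\nu_\theta;L)-H(\nu_\theta;aLS)$. Taking expectations, and using~\eqref{eq:H1} to remove the factor $a$, proves the theorem.
\end{proof}

\section{Schottky systems}\label{sec:schottky}

In Sections~\ref{sec:schottky}--\ref{sec:full} we assume that $m\geq2$.

\begin{definition}
A \emph{Schottky system} is a finite family $\{g_i\}_{i\in I}\subset\Aut(\Bb^m)$, together with disjoint non-empty compact sets $U^+,U^-\subset\partial\Bb^m$, such that:
\begin{enumerate}
\item the sets $g_iU^+$ are pairwise disjoint subsets of $U^+$, and $g_i^{-1}U^-\subset U^-$,
\item $J_{g_i}\leq1/2$ on $U^+$ and $J_{g_i^{-1}}\leq1/2$ on $U^-$,
\item the $g_i$ generate a Zariski dense group.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:schottky}
If $\Gamma<\Aut(\Bb^m)$ is discrete and Zariski dense and $0<s<\delta(\Gamma)$, then $\Gamma$ contains a Schottky system with $J_{g_i^{-1}}\geq\abs I^{-1/s}$ on $U^-$ for all $i\in I$.
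\end{proposition}

\begin{proof}
For $\Oc\subset\overline{\Bb^m}\times\overline{\Bb^m}$, let $\Gamma_{\Oc}:=\{\gamma\in\Gamma:(\gamma0,\gamma^{-1}0)\in\Oc\}$. The critical exponent of a finite union of subsets of $\Gamma$ is the largest of their exponents. So by compactness there is a pair $(x,y)$ such that $\Gamma_{\Oc}$ has exponent $\delta(\Gamma)$ for every neighborhood $\Oc$ of $(x,y)$. By discreteness, $x,y\in\partial\Bb^m$. Multiplying on the left by $\gamma_0\in\Gamma$ shows that $(\gamma_0x,y)$ has the same property. Hence we may assume $x\neq y$.

Let $U^+$ and $U^-$ be disjoint compact neighborhoods of $x$ and $y$ in the sphere. Fix $\Oc$ so small that every $\gamma\in\Gamma_{\Oc}$ satisfies
$$
\gamma U^+\subset U^+,\qquad\gamma^{-1}U^-\subset U^-,\qquad J_\gamma|_{U^+}\asymp J_{\gamma^{-1}}|_{U^-}\asymp e^{-d_{\Bb}(0,\gamma0)}.
$$
This is possible by north-south dynamics and the formula for $J_\gamma$.

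Next choose $\psi_1=\mathrm{id},\psi_2,\dots,\psi_q\in\Gamma$ such that the points $y,\psi_1x,\dots,\psi_qx$ are distinct and the operators $\Ad(\psi_a)$ have the same linear span as $\Ad(\Aut(\Bb^m))$. They can be chosen one at a time, since each choice must avoid only finitely many proper algebraic subsets. Take $\gamma_*\in\Gamma$ with $(\gamma_*0,\gamma_*^{-1}0)$ very close to $(x,y)$, and put $f_a:=\gamma_*\psi_a\gamma_*$. By north-south dynamics, the sets $f_aU^+$ are pairwise disjoint subsets of $U^+$, and $f_a^{-1}U^-\subset U^-$.

Fix $s<s'<\delta(\Gamma)$. For arbitrarily large $R$, at least $e^{s'R}$ elements $\gamma\in\Gamma_{\Oc}$ satisfy $R\leq d_{\Bb}(0,\gamma0)\leq R+1$. Suppose $\gamma,\gamma'$ are two of them and $z\in\gamma U^+\cap\gamma'U^+$. By~\eqref{eq:cocycle}, both $\varrho(z,\gamma0)$ and $\varrho(z,\gamma'0)$ are $O(e^{-R})$. So $d_{\Bb}(\gamma0,\gamma'0)$ is bounded independently of $R$. By discreteness we can therefore select $\gamma_1,\dots,\gamma_N$ among these elements with the sets $\gamma_bU^+$ pairwise disjoint and $N\geq ce^{s'R}$, where $c>0$ does not depend on $R$.

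Let the $g_i$ be the products $\gamma_bf_a$. Condition (1) holds by construction. Since $J_{g_i}|_{U^+}\asymp J_{g_i^{-1}}|_{U^-}\asymp e^{-R}$, condition (2) and the required lower bound hold when $R$ is large.

Finally, the group generated by the $g_i$ contains $f_1^{-1}f_a=\gamma_*^{-1}\psi_a\gamma_*$ for all $a$. Hence it acts irreducibly on the simple Lie algebra $\mathfrak{su}(m,1)$. The group is infinite, so the Lie algebra of its Zariski closure is a non-zero invariant subspace. This proves (3).
\end{proof}

Fix a Schottky system. Give $I^{\Zb}$ the uniform Bernoulli measure, and let $T$ be the left shift. For $\omega\in I^{\Zb}$, define points $X(\omega)\in U^+$ and $\theta(\omega)\in U^-$ by
$$
\{X(\omega)\}=\bigcap_kg_{\omega_0}\cdots g_{\omega_k}U^+,\qquad\{\theta(\omega)\}=\bigcap_kg_{\omega_{-1}}^{-1}\cdots g_{\omega_{-k}}^{-1}U^-.
$$
These random points are independent. Denote their laws by $\mu$ and $\eta$, and let $K$ be the image of $X$. Note that $g_{\omega_0}^{-1}$ maps $X(\omega)$ to $X(T\omega)$ and $\theta(\omega)$ to $\theta(T\omega)$. Put
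$$
\tau(\omega):=-\log J_{g_{\omega_0}^{-1}}(\theta(\omega)),\qquad\tau_k:=\sum_{j<k}\tau\circ T^j,\qquad\chi:=\Eb\tau,\qquad h:=\log\abs I.
$$
The function $\tau$ is bounded and $\tau\geq\log2$. For the system in Proposition~\ref{prop:schottky} we have $h/\chi\geq s$.

If $g$ is a product of the $g_i$, $z\in U^+$, and $\xi\in U^-$, then~\eqref{eq:cocycle} gives
\begin{equation}\label{eq:distortion}
\frac{J_g(z)}{J_{g^{-1}}(\xi)}=\frac{\varrho(gz,\xi)^2}{\varrho(z,g^{-1}\xi)^2}\asymp1,
\end{equation}
with constants independent of $g$. In particular, $J_g\asymp e^{-\tau_k(\omega)}$ on $U^+$ when $g=g_{\omega_0}\cdots g_{\omega_{k-1}}$.

\begin{lemma}\label{lem:conical}
If the $g_i$ lie in a discrete group $\Gamma$, then $K\subset\Lambda_c(\Gamma)$.
\end{lemma}

\begin{proof}
Let $g=g_{\omega_0}\cdots g_{\omega_{k-1}}$. By~\eqref{eq:cocycle}, $\varrho(g^{-1}0,g^{-1}\theta)^2\leq2^{-k}$. So for large $k$ the point $g^{-1}0$ is close to $U^-$, and hence stays away from $g^{-1}X\in U^+$. Thus
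$$
\varrho(X,g0)^2=\frac{1-\norm{g0}^2}{\varrho(g^{-1}X,g^{-1}0)^2}=O\big(1-\norm{g0}^2\big).\qedhere
$$
\end{proof}

The next lemma is proved by a classical argument of Furstenberg.

\begin{lemma}\label{lem:null}
Every proper real algebraic subset of $\partial\Bb^m$ is $\eta$-null.
\end{lemma}

\begin{proof}
Otherwise, consider the irreducible algebraic subsets of positive measure and least possible dimension. Two distinct ones meet in a null set. So the largest measure among them is attained, and by only finitely many. Since $\eta$ is the average of the measures $(g_i^{-1})_*\eta$, each $g_i$ permutes these finitely many sets. Their union is a proper algebraic subset containing an orbit of a Zariski dense group, which is impossible.
\end{proof}

\section{The mass of tubes}\label{sec:tubes}

We keep the Schottky system fixed, and use the notation $\nu_\theta$, $\mu_{\theta,y}$ and $Y$ of Section~\ref{sec:shear}, with $\Theta=U^-$ and $\Rb^d=\Cb^m$. Define cylinders and tubes by
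$$
K_k(\omega):=g_{\omega_0}\cdots g_{\omega_{k-1}}K,\qquad\Tc_r(\omega):=\{x\in K:\norm{\pi_\theta(x)-Y}\leq r\}.
$$
The entropy along the fibers is
$$
\beta:=\Eb\,\iota,\qquad\text{where}\quad\iota(\omega):=-\log\mu_{\theta,Y}(K_1(\omega)).
$$

\begin{proposition}\label{prop:tubes}\
\begin{enumerate}
\item For $\eta$-a.e. $\theta$, the measure $\nu_\theta$ is exact dimensional of dimension $(h-\beta)/\chi$.
\item $\dim K\geq(2h-\beta)/(2\chi)$.
\item If $\beta>0$, then almost surely $\mu_{\theta,Y}$ has no atoms.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:similarity} and the disjointness of the cylinders give
\begin{equation}\label{eq:pullback}
\mu\big(K_k(\omega)\cap\Tc_r(\omega)\big)=e^{-kh}\,\mu\big(\Tc_{re^{\tau_k(\omega)}}(T^k\omega)\big).
\end{equation}
Let $\iota_r:=-\log\big(\mu(K_1\cap\Tc_r)/\mu(\Tc_r)\big)$. Apply the Besicovitch differentiation and covering theorems~\cite[Chapter 2]{Mat} to the measures $(\pi_\theta)_*(\mu|_{g_iK})\leq\nu_\theta$. They show that $\iota_r\to\iota$ almost surely as $r\to0$, and that $\Pb(\sup_r\iota_r>\lambda)\leq C\abs Ie^{-\lambda}$. In particular, $\sup_r\iota_r$ is integrable.

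Let $D$ bound the diameters of the sets $\pi_\theta(K)$, and put $r_n:=De^{-\tau_n(\omega)}$. Iterating~\eqref{eq:pullback} gives, for $0\leq k\leq n$,
$$
-\log\mu(K_k\cap\Tc_{r_n})=kh+\sum_{j=k}^{n-1}\Big(h-\iota_{r_ne^{\tau_j(\omega)}}(T^j\omega)\Big).
$$
The radius in the $j$th term is at most $D2^{j-n}$. The functions $\sup_{r\leq D2^{-N}}\abs{\iota_r-\iota}$ tend to $0$ in $L^1$ as $N\to\infty$. Apply the ergodic theorem to these functions for $j\leq n-N$, and note that the last $N$ terms are $o(n)$ by integrability. We obtain, almost surely and uniformly in $k\leq n$,
\begin{equation}\label{eq:mass}
-\log\mu(K_k\cap\Tc_{r_n})=kh+(n-k)(h-\beta)+o(n).
\end{equation}
Since $\tau_n/n\to\chi$, the case $k=0$ proves (1).

For (2), note that~\eqref{eq:compare}, \eqref{eq:cocycle} and~\eqref{eq:distortion} give $c>0$ such that
$$
\norm{x-X}\geq\varrho(x,X)^2>ce^{-2\tau_k}\qquad\text{for all }x\in K\smallsetminus K_k.
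$$
Fix $\eps\in(0,1)$ and let $n=\lfloor(2-\eps)k\rfloor$. The maps $\pi_\theta$ are uniformly Lipschitz on $K$. So for large $k$, the Euclidean ball of radius $ce^{-2\tau_k}$ about $X$ meets $K$ inside $K_k\cap\Tc_{r_n}$. By~\eqref{eq:mass}, the lower local dimension of $\mu$ is almost everywhere at least
$$
\frac{h+(1-\eps)(h-\beta)}{2\chi}.
$$
The mass distribution principle now gives (2).

For (3), Equation~\eqref{eq:pullback} shows that
$$
\frac{\mu(K_k\cap\Tc_r)}{\mu(\Tc_r)}=\exp\Big(-\sum_{j<k}\iota_{re^{\tau_j(\omega)}}(T^j\omega)\Big).
$$
Letting $r\to0$ gives $\mu_{\theta,Y}(K_k)=\exp(-\sum_{j<k}\iota(T^j\omega))$. If $\beta>0$, this tends to $0$ as $k\to\infty$. Hence $\mu_{\theta,Y}(\{X\})=0$ almost surely.
\end{proof}

\section{Projections of full dimension}\label{sec:full}

\begin{theorem}\label{thm:full}
For every Schottky system, either $\beta=0$ or $h-\beta=(2m-2)\chi$.
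\end{theorem}

To prove this, assume $\beta>0$ and set $l:=2m-2$. We will apply Theorem~\ref{thm:shear}. Let $\xi^1,\dots,\xi^l$ be independent points with law $\eta$, also independent of $\omega$. Let $\Fc$ be generated by these points and $(\omega_n)_{n<0}$. For $j\geq1$ put
$$
G_j:=g_{\omega_{-1}}^{-1}\cdots g_{\omega_{-j}}^{-1},\qquad\xi^0:=\theta(T^{-j}\omega),\qquad\rho_j:=J_{G_j}(\xi^0)=e^{-\tau_j(T^{-j}\omega)}.
$$
Then $\theta=G_j\xi^0$, and $G_j,\xi^0,\dots,\xi^l$ are independent. Define
$$
\theta_j^i:=G_j\xi^i,\qquad L_j:=\rho_j\,\mathrm{Id},\qquad E_j:=\theta^\perp.
$$

\begin{lemma}
Assumptions \emph{(A)}, \emph{(B)} and \emph{(C)} hold.
\end{lemma}

\begin{proof}
Each $\theta_j^i$ has law $\eta$. Put $\zeta^i:=\theta_j^i-\theta$. By~\eqref{eq:cocycle} and~\eqref{eq:distortion} we have $\varrho(\theta_j^i,\theta)=O(\rho_j)$. Thus
$$
\norm{\zeta^i}=O(\rho_j),\qquad\abs{\ip{\zeta^i,\theta}}=O(\rho_j^2),\qquad\rho_j\leq2^{-j}.
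$$
This gives (A). It also gives (B), because $\pi$ is smooth near $U^-\times U^+$. By Lemma~\ref{lem:slide},
$$
v_j^i=c(\theta,X,X')\,\zeta^i/\rho_j+O(\rho_j).
$$
In particular, $\dist(v_j^i,\theta^\perp)=O(\rho_j)$. The scalar $c(\theta,X,X')$ does not depend on $i$ or $j$, and it is almost surely non-zero by Proposition~\ref{prop:tubes}(3). So it remains to bound from below the least singular value of the real matrix with columns $\zeta^i/\rho_j$.

For $p\in U^+$, let $\sigma(p)$ be the least singular value of the real matrix with columns $\pi_p(\xi^i)-\pi_p(\xi^0)$. The preimage under $\pi_p$ of a proper real affine subspace of $-p+p^\perp$ lies in a proper algebraic subset of the sphere. By Lemma~\ref{lem:null}, $\sigma(p)>0$ almost surely for each fixed $p$. The function $p\mapsto\Pb(\sigma(p)\leq t)$ is upper semicontinuous. So Dini's theorem shows that it tends to $0$ as $t\to0$, uniformly on $U^+$.

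Fix $x_0\in U^+$ and take $p:=G_j^{-1}x_0$. This point lies in $U^+$ and is independent of $\xi^0,\dots,\xi^l$. Hence $1/\sigma(p)$ is bounded in probability. By Lemma~\ref{lem:similarity}, the configuration $\pi_{x_0}(\theta),\pi_{x_0}(\theta_j^1),\dots,\pi_{x_0}(\theta_j^l)$ is similar to $\pi_p(\xi^0),\dots,\pi_p(\xi^l)$. The ratio is $J_{G_j^{-1}}(x_0)$, which is comparable to $\rho_j$ by~\eqref{eq:distortion}. So for any unit vector $t\in\Rb^l$, Taylor's theorem gives
$$
\rho_j\sigma(p)\leq C\Big\|\sum_it_i\big(\pi_{x_0}(\theta_j^i)-\pi_{x_0}(\theta)\big)\Big\|\leq C'\Big\|\sum_it_i\zeta^i\Big\|+C'\rho_j^2.
$$
This proves (C).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Fix $\eps>0$ and $N\geq1$. Apply Theorem~\ref{thm:shear} with $t_j=\rho_{j-N}/\rho_j$ and $R=e^{N\norm\tau_\infty}$. The measure $\nu_\theta$ is supported on a translate of $\theta^\perp$, so $H(\nu_\theta;L_jS_{E_j,t_j})=H(\nu_\theta;\rho_{j-N})$. Also $\Eb\log t_j=N\chi$. Hence
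$$
\liminf_{j\to\infty}\Eb\big[H(\nu_\theta;\rho_j)-H(\nu_\theta;\rho_{j-N})\big]\geq lN\chi-\eps N\norm\tau_\infty-C_\eps.
$$
On the other hand, Proposition~\ref{prop:tubes}(1) and bounded convergence give $\frac1j\Eb H(\nu_\theta;\rho_j)\to h-\beta$. Summing over the multiples $j$ of $N$ therefore yields
$$
h-\beta\geq l\chi-\eps\norm\tau_\infty-C_\eps/N.
$$
Let $N\to\infty$ and then $\eps\to0$. The reverse inequality holds because $\nu_\theta$ is supported on an affine space of real dimension $l$.
\end{proof}

\section{Finishing the proof}

We can now prove Theorem~\ref{thm:main}. Recall its statement.

\begin{theorem}
If $\Gamma<\Aut(\Bb^m)$ is discrete and non-elementary, and the complex affine span of $\Lambda(\Gamma)$ has dimension $k$, then
$$
\dim\Lambda_c(\Gamma)=\min\{\delta(\Gamma),k-1+\delta(\Gamma)/2\}.
$$
\end{theorem}

\begin{proof}
Write $\delta=\delta(\Gamma)$. Automorphisms are bi-Lipschitz on the sphere, so we may conjugate $\Gamma$ and assume that the span is $\Cb^k\times\{0\}$. Then $\Gamma$ acts properly on $\Bb^k\times\{0\}$. Restricting to this ball changes neither $\delta$ nor $\Lambda_c(\Gamma)$, so we may assume $k=m$. If $m=1$, then $2d_{\Bb}$ has curvature $-1$, and the dimension is $\delta/2$ by~\cite{BJ}. So let $m\geq2$.

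Suppose first that $\Gamma$ is not Zariski dense. Its Zariski closure is then a proper closed non-discrete subgroup with no fixed point in $\overline{\Bb^m}$. By Chen--Greenberg~\cite[Sections 2.5 and 4.4]{CG}, such a group preserves a proper totally geodesic submanifold, and every totally geodesic submanifold is equivalent to a complex or a real ball. The boundary of this submanifold contains $\Lambda(\Gamma)$. Since $k=m$, after conjugation it is $\Bb^m\cap\Rb^m$. There $d_{\Bb}$ has curvature $-1$, so $\dim\Lambda_c(\Gamma)=\delta\leq m-1$ by~\cite{BJ,Pau}. This agrees with the formula.

Now suppose that $\Gamma$ is Zariski dense.

\medskip
\noindent\textbf{Claim:} $\dim\Lambda_c(\Gamma)\leq\min\{\delta,m-1+\delta/2\}$.

\medskip
\noindent\emph{Proof of Claim:} Put $r_\gamma:=e^{-d_{\Bb}(0,\gamma0)}$. The set $\Lambda_c(\Gamma)$ is the union over integers $C\geq1$ of the sets of points lying in infinitely many of the shadows
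$$
\{x\in\partial\Bb^m:\varrho(x,\gamma0)\leq Cr_\gamma\}.
$$
By~\eqref{eq:compare}, each shadow has diameter $O(r_\gamma)$. If $x$ is one of its points, then its projection to $\Cb\cdot x$ has diameter $O(r_\gamma^2)$. So it can also be covered by $O(r_\gamma^{-(2m-2)})$ balls of radius $r_\gamma^2$. Since $\sum_\gamma r_\gamma^s<\infty$ for $s>\delta$, these two covers give the two bounds. \hfill$\blacktriangleleft$

\medskip
\noindent\textbf{Claim:} $\dim\Lambda_c(\Gamma)\geq\min\{s,m-1+s/2\}$ whenever $0<s<\delta$.

\medskip
\noindent\emph{Proof of Claim:} Take the Schottky system from Proposition~\ref{prop:schottky}, so that $h/\chi\geq s$. By Lemma~\ref{lem:conical} and Proposition~\ref{prop:tubes}(2),
$$
\dim\Lambda_c(\Gamma)\geq\frac h{2\chi}+\frac{h-\beta}{2\chi}.
$$
By Theorem~\ref{thm:full}, the last term is either $h/2\chi$ or $m-1$. \hfill$\blacktriangleleft$

\medskip
Letting $s\to\delta$ completes the proof.
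\end{proof}

\section{Self-affine sets}\label{sec:affine}

We now prove Theorem~\ref{thm:affine}. The notation of Sections~\ref{sec:schottky}--\ref{sec:full} is reused for the analogous objects.

\subsection{Lyapunov exponents and partial dimensions}
Give $I^{\Zb}$ the measure $p^{\Zb}$, and put $h:=-\sum_i p_i\log p_i$. The point $X(\omega):=\lim_n\varphi_{\omega_0}\cdots\varphi_{\omega_n}(0)$ has law $\mu$. Let
$$
G_j:=A_{\omega_{-j}}\cdots A_{\omega_{-1}},
$$
and let $\sigma_1\geq\dots\geq\sigma_d$ denote singular values.

By the Zariski density hypothesis, the semigroup generated by the $A_i$ acts strongly irreducibly and proximally on each $\wedge^a\Rb^d$, and the Lyapunov exponents are distinct; see~\cite{GM,BL,BQ2}. So almost surely
$$
\tfrac1j\log\sigma_a(G_j)\to-\chi_a,\qquad0<\chi_1<\dots<\chi_d.
$$
The \emph{Lyapunov dimension} of $\mu$ is the largest $s\in[0,d]$ with
$$
\chi_1+\dots+\chi_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\chi_{\lfloor s\rfloor+1}\leq h.
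$$

Let $\Rb^d=V^0\supset V^1\supset\dots\supset V^d=\{0\}$ be the Oseledets flag of $(G_j)$. Thus $V^a$ has codimension $a$, depends only on $(\omega_n)_{n<0}$, and satisfies $V^a(\omega)=G_j^{-1}V^a(T^{-j}\omega)$. Its law is stationary. By strong irreducibility, this law gives zero mass to every hyperplane in the Pl\"ucker embedding~\cite[Chapter III]{BL}.

Choose measurably an orthonormal basis $f_1,\dots,f_d$ with $V^a=\mathrm{span}(f_{a+1},\dots,f_d)$. Let $\Pi_a$ be the orthogonal projection onto $(V^a)^\perp$. We use the following Ledrappier--Young formula.

\begin{theorem}[{Feng~\cite[Theorems 1.3 and 1.4, Section 6]{Feng}; see also B\'ar\'any--K\"aenm\"aki~\cite{BK}}]\label{thm:LY}
There are $\Delta_1,\dots,\Delta_d\in[0,1]$ with the following property. Almost surely, for all $0\leq a<b\leq d$, the image under $\Pi_b$ of the conditional measure of $\mu$ on $X+V^a$ is exact dimensional of dimension $\Delta_{a+1}+\dots+\Delta_b$. If the system is strongly separated, then $\sum_a\Delta_a\chi_a=h$.
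\end{theorem}

In particular, $\mu$ is exact dimensional of dimension $\sum_a\Delta_a$. So Theorem~\ref{thm:affine}(1) follows from the next result, which shows that $(\Delta_a)$ has the form $(1,\dots,1,t,0,\dots,0)$.

\begin{theorem}\label{thm:fill}
If $1\leq k<d$ and $\Delta_{k+1}>0$, then $\Delta_k=1$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:fill}}
Let $\Theta$ be the Grassmannian of subspaces of codimension $k$, and let $\pi_\theta$ be the orthogonal projection onto $\theta^\perp$. Take $\theta:=V^k$, with law $\eta$. Let $W$ have law $\eta$ and be independent of $\omega$. Let $\Fc$ be generated by $W$ and $(\omega_n)_{n<0}$. Put
$$
\theta_j':=G_j^{-1}W,\qquad\rho_j:=\sigma_{k+1}(G_j)/\sigma_k(G_j).
$$
Then $\theta_j'$ also has law $\eta$. The gaps between the contraction rates single out one direction in which $\theta_j'$ differs from $\theta$.

\begin{lemma}\label{lem:tilt}
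There are $c>0$ and real random variables $\lambda_j$, with $\abs{\lambda_j}$ and $1/\abs{\lambda_j}$ bounded in probability, such that with probability tending to $1$,
$$
\norm{\pi_{\theta_j'}-\pi_\theta-\lambda_j\rho_j\big(f_kf_{k+1}^T+f_{k+1}f_k^T\big)}\leq\rho_je^{-cj}.
$$
\end{lemma}

\begin{proof}
Choose orthonormal bases $(e_a)$ and $(e_a')$, depending only on $G_j$, with $G_je_a=\sigma_ae_a'$. The subspaces $W$ and $V^a(T^{-j}\omega)$ are independent of $G_j$.

Almost surely, $V^a(T^{-j}\omega)$ is the graph of a matrix $Z^a=(Z^a_{xy})_{x\leq a<y}$ from $\mathrm{span}(e'_{a+1},\dots,e'_d)$ to $\mathrm{span}(e'_1,\dots,e'_a)$. Likewise, $W$ is the graph of a matrix $Z'$ of the same shape as $Z^k$. The entries of these matrices are ratios of Pl\"ucker coordinates. Hyperplane sections are null, and $W$ is independent of $V^k(T^{-j}\omega)$. Hence, for each fixed basis $(e'_a)$, the entries are almost surely finite and
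$$
\lambda:=Z^k_{k,k+1}-Z'_{k,k+1}\neq0.
$$
As in Section~\ref{sec:full}, Dini's theorem on the compact set of orthonormal bases makes these statements uniform. So all the entries, and also $1/\abs\lambda$, are bounded in probability.

Fix $c>0$ with $4c<\min_a(\chi_{a+1}-\chi_a)$. With probability tending to $1$, all the entries are at most $e^{cj}$ in absolute value and $\sigma_{a+1}/\sigma_a\leq e^{-4cj}$ for all $a$. In the basis $(e_a)$, the subspace $V^a(\omega)$ is the graph of the matrix $(Z^a_{xy}\sigma_y/\sigma_x)$. Since this holds for every $a$, we get $f_a=\pm e_a+O(e^{-3cj})$.

In the same basis, $\theta$ and $\theta_j'$ are graphs of matrices of norm $O(\rho_je^{cj})$. Their $(k,k+1)$ entries are $Z^k_{k,k+1}\rho_j$ and $Z'_{k,k+1}\rho_j$, and all their other entries are $O(\rho_je^{-3cj})$. The projection onto the orthogonal complement of the graph of $M$ is $\Pi-M-M^T+O(\norm M^2)$, where $\Pi$ is the projection onto $\mathrm{span}(e_1,\dots,e_k)$. Therefore
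$$
\pi_{\theta_j'}-\pi_\theta=\lambda\rho_j\big(e_ke_{k+1}^T+e_{k+1}e_k^T\big)+O(\rho_je^{-2cj}).
$$
Replacing $e_k,e_{k+1}$ by $\pm f_k,\pm f_{k+1}$ proves the lemma, with $\lambda_j=\pm\lambda$.
\end{proof}

For $a,r>0$, let $L(a,r)$ act by $a$ on $V^{k-1}$ and by $r$ on $(V^{k-1})^\perp$. Put
$$
\Hc(a,r):=H(\nu_\theta;L(a,r)),\qquad\nu_\theta=(\Pi_k)_*\mu.
$$
Let $\kappa:=\chi_{k+1}-\chi_k$, so that $\rho_j=e^{-\kappa j+o(j)}$ almost surely. Fix $\alpha\in(0,1)$ with $\kappa(1-\alpha)<c\alpha$, and put $r_n:=e^{-\kappa n}$.

Arrange the pairs $(n,j)$ with $\alpha n\leq j\leq n$ in a single sequence. We apply Theorem~\ref{thm:shear} along this sequence, with $l=1$, the point $\theta_j'$, the matrix $L=L(\rho_j,r_n)$, and the subspace $E=\Rb f_k$. By the choice of $\alpha$, we have $\rho_je^{-cj}\norm{L^{-1}}\to0$ in probability. So Lemma~\ref{lem:tilt} gives
$$
L^{-1}(\pi_{\theta_j'}-\pi_\theta)=\lambda_j\big(f_kf_{k+1}^T+f_{k+1}f_k^T\big)+o(1)
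$$
in probability, and (A) and (B) hold. Since $X-X'\in V^k$,
$$
v=\lambda_j\ip{X-X',f_{k+1}}f_k+o(1).
$$
Because $\Delta_{k+1}>0$, Theorem~\ref{thm:LY} shows that $(\Pi_{k+1})_*\mu_{\theta,Y}$ almost surely has no atoms. Hence $\ip{X-X',f_{k+1}}\neq0$ almost surely, and (C) holds.

Fix $\eps>0$ and $N\geq1$. The ratio $t=\rho_{j-N}/\rho_j$ lies in $[e^{-C_0N},e^{C_0N}]$, where $C_0$ depends only on the $A_i$. Since $\nu_\theta$ is supported on $(V^k)^\perp$, we have $H(\nu_\theta;LS_{E,t})=\Hc(\rho_{j-N},r_n)$. So for all large $n$ and all $j\in[\alpha n,n]$, Theorem~\ref{thm:shear} gives
$$
\Eb\big[\Hc(\rho_j,r_n)-\Hc(\rho_{j-N},r_n)\big]\geq\Eb\log(\rho_{j-N}/\rho_j)-\eps C_0N-C_\eps-1.
$$
Sum this over $j=n,n-N,n-2N,\dots$ in $[\alpha n,n]$, and divide by $n$. Letting $n\to\infty$, then $N\to\infty$, and then $\eps\to0$, we obtain
\begin{equation}\label{eq:gain}
\liminf_{n\to\infty}\frac1n\Eb\big[\Hc(\rho_n,r_n)-\Hc(\rho_{\lfloor\alpha n\rfloor},r_n)\big]\geq(1-\alpha)\kappa.
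\end{equation}

We now bound the same quantity from above. Put $\Delta:=\Delta_1+\dots+\Delta_{k-1}$. By Theorem~\ref{thm:LY} and~\eqref{eq:H1}, almost surely
$$
\Hc(\rho_n,r_n)=(\Delta+\Delta_k)\kappa n+o(n).
$$
Next use a grid adapted to the basis $f_1,\dots,f_d$. Conditioning on the exact value of $\Pi_{k-1}X$, rather than on its grid cell, can only lower entropy. So the chain rule gives
$$
\Hc(a,r)\geq H\big((\Pi_{k-1})_*\mu;r\big)+\int H(\nu^y;a)\,d(\Pi_{k-1})_*\mu(y)-O(1),
$$
where the $\nu^y$ are the conditional measures of $\nu_\theta$ on the fibers of $\Pi_{k-1}$. These are exact dimensional of dimension $\Delta_k$ by Theorem~\ref{thm:LY}. Hence almost surely
$$
\Hc(\rho_{\lfloor\alpha n\rfloor},r_n)\geq(\Delta+\alpha\Delta_k)\kappa n-o(n).
$$
All these entropies are $O(n)$ uniformly in $\omega$, so we may take expectations. The left side of~\eqref{eq:gain} is therefore at most $(1-\alpha)\kappa\Delta_k$. Thus $\Delta_k=1$. \qed

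\subsection{From measures to sets}
For $0\leq s<d$ and $k=\lfloor s\rfloor$, put
$$
\phi^s(A):=\norm{\wedge^kA}^{k+1-s}\norm{\wedge^{k+1}A}^{s-k},\qquad P(s):=\lim_{n\to\infty}\frac1n\log\sum_{w\in I^n}\phi^s(A_w).
$$
Here $A_w$ is the product of the $A_i$ along the word $w$, and the norms are operator norms. The function $P$ is strictly decreasing, and the \emph{affinity dimension} is $\sup\{s\in[0,d):P(s)\geq0\}$. It is at least $\dim K$ by~\cite{Fal}.

So to prove Theorem~\ref{thm:affine}(2), it suffices to fix $s$ with $P(s)>0$ and show that $\dim K\geq s$. This step is a case of the variational principle of Morris--Sert~\cite{MS}, and we give a direct argument.

Choose $C_1$ so that $\norm{(\wedge^aA_i)^{-1}}\leq e^{C_1}$ for all $a$ and $i$. Fix $\eps\in(0,1)$ with $\eps C_1<P(s)$. Let $u$ be uniform in $I^q$. As $q\to\infty$, the law of the line through $(\wedge^aA_u)v$ converges, uniformly in $v\neq0$, to a stationary measure that gives zero mass to hyperplanes~\cite[Chapter III]{BL}. Hence there are $q\geq1$ and $c\in(0,1)$ such that
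$$
\Pb\big(\abs{\ip{(\wedge^aA_u)v,v'}}\geq c\big)\geq1-\eps
$$
for all $a$ and all unit vectors $v,v'\in\wedge^a\Rb^d$.

Let $w\in I^n$, and take for $v'$ a top right singular vector of $\wedge^aA_w$. We always have $\norm{\wedge^a(A_wA_u)v}\geq e^{-C_1(n+q)}$ and $\norm{\wedge^aA_w}\leq1$. It follows that
\begin{equation}\label{eq:growth}
\Eb\log\norm{\wedge^a(A_wA_u)v}\geq\log\norm{\wedge^aA_w}+\log c-\eps C_1(n+q).
\end{equation}

Now consider the iterated system indexed by the words $wu\in I^{n+q}$. It is strongly separated and has attractor $K$. Its linear parts generate a finite index subgroup of the original group, so the Zariski density hypothesis still holds. Give $wu$ the weight $p_w\abs I^{-q}$, where $p_w$ is the probability vector proportional to $\phi^s(A_w)$. Let $h$ and $\chi_a$ be the resulting entropy and exponents.

Applying~\eqref{eq:growth} to the successive factors of a random product gives
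$$
-(\chi_1+\dots+\chi_a)\geq\sum_wp_w\log\norm{\wedge^aA_w}+\log c-\eps C_1(n+q).
$$
Take the convex combination of the cases $a=k$ and $a=k+1$ that appears in $\phi^s$, and use $h\geq-\sum_wp_w\log p_w$. This yields
$$
h-\big(\chi_1+\dots+\chi_k+(s-k)\chi_{k+1}\big)\geq\log\sum_{w\in I^n}\phi^s(A_w)+\log c-\eps C_1(n+q).
$$
The right side is positive for large $n$. The corresponding self-affine measure then has Lyapunov dimension at least $s$. By Theorem~\ref{thm:affine}(1), $\dim K\geq s$. \qed

\end{document}
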